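\documentclass[oneside,12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\OP}{\operatorname}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Translated points of $C^0$-small contactomorphisms]{The translated points of a $C^0$-small contactomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the homological form of Sandon's conjecture on translated points in a $C^0$-neighborhood of the identity, for every closed contact manifold and every contact form. No bound is imposed on the conformal factor, and the contactomorphism need not be contact isotopic to the identity. The proof rests on a Weinstein neighborhood of the diagonal in which the conformal factor may take any positive value. The same neighborhood gives spectral numbers that are Lipschitz for the $C^0$-distance, a Lusternik--Schnirelmann theorem for contact homeomorphisms close to the identity, and the optimal transverse displacement below which a contactomorphism of the standard sphere must have translated points.
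\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Introduction}

Throughout, $Y$ is a closed connected manifold of dimension $2n+1\ge 3$ equipped with a contact form $\alpha$. We write $\xi=\ker\alpha$, and we denote the Reeb vector field by $R$ and its flow by $\phi^t_R$. A {\bf contactomorphism} is a diffeomorphism $\phi$ of $Y$ such that $\phi^*\alpha=a_\phi\alpha$ for a positive function $a_\phi$, its {\bf conformal factor}. A point $x\in Y$ is a {\bf translated point} of $\phi$ with {\bf time-shift} $t\in\R$ if
$$\phi(x)=\phi_R^t(x)\quad\text{and}\quad a_\phi(x)=1.$$
It is {\bf non-degenerate} if no non-zero vector in $\ker (da_\phi)_x$ is fixed by the differential of $\phi_R^{-t}\circ\phi$.

Sandon proposed translated points as the contact counterpart of Hamiltonian fixed points. She conjectured that a contactomorphism which is contact isotopic to the identity has at least as many of them as a function on $Y$ must have critical points \cite{Sandon13}. In this generality the conjecture is false: Cant found contactomorphisms of the standard sphere without any translated point \cite{CantSphere}, and Hedicke and Shelukhin found examples on other manifolds \cite{HedickeShelukhin}. The question that remains on an arbitrary contact manifold is how small a contactomorphism must be in order to have translated points. We show that it suffices for it to be small in the $C^0$-topology.

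Fix a Riemannian distance $d$ on $Y$, and set $d(\phi,\psi)=\max_x d(\phi(x),\psi(x))$ for continuous maps $\phi,\psi\colon Y\to Y$. Fix also a finite field $\kk$, which is the coefficient field of all cohomology groups and sheaves. The {\bf cup-length} $\OP{cl}(Y)$ is the largest number of classes of positive degree in $H^*(Y)$ whose product is non-zero.

The results are as follows.
\begin{itemize}
\item Theorem \ref{thm:Main} bounds from below the number of translated points of a $C^0$-small contactomorphism. Nothing is assumed about the contact manifold or its Reeb flow.
\item Theorem \ref{thm:Homeo} selects time-shifts that depend in a Lipschitz way on the map, and extends the existence statement to uniform limits of contactomorphisms. The contact manifold is again arbitrary.
\item Theorem \ref{thm:Sphere} gives an explicit and optimal version of Theorem \ref{thm:Main} for the standard sphere.
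\item Proposition \ref{prop:Chart} is the neighborhood theorem on which the proofs are based.
\end{itemize}

\begin{thm}[Main Theorem]
\label{thm:Main}
There are constants $\epsilon,C>0$, depending only on $(Y,\alpha,d)$, with the following property. Every contactomorphism $\phi$ with $d(\phi,\id)<\epsilon$ has at least
$$\OP{cl}(Y)+1$$
translated points whose time-shifts satisfy $|t|\le C\,d(\phi,\id)$. If all such translated points are non-degenerate, then there are at least
$$\sum_{i=0}^{2n+1}\dim H^i(Y)$$
of them.

The same two estimates hold, without the restriction on the time-shifts, whenever there is a continuous function $\sigma\colon Y\to\R$ such that
\begin{equation}
\label{eq:transverse}
d\big(x,\phi_R^{-\sigma(x)}(\phi(x))\big)<\epsilon\quad\text{for all }x\in Y.
\end{equation}
\end{thm}

\begin{rem}
\label{rem:Scope}
\begin{enumerate}
\item The distance $d(\phi,\id)$ gives no control on $a_\phi$. For instance, cut off the contact dilation vector field inside a Darboux ball of diameter less than $\epsilon$. Its flow stays $\epsilon$-close to the identity for all time, while the conformal factor at the center is unbounded.
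\item We do not assume that $\phi$ is contact isotopic to the identity, let alone through small maps.
\item The estimates are homological. We do not prove the bound by the minimal number of critical points of a function on $Y$. For Hamiltonian diffeomorphisms, the global form of that stronger bound is now known to fail; see \cite{BlakeyKrutowski} and the references there.
\end{enumerate}
\end{rem}

Sandon's treatment of small contactomorphisms in \cite{Sandon13} places the Legendrian graph $\{(x,\phi(x),\log a_\phi(x))\}$ in a jet neighborhood of the diagonal. This proves her conjecture for $C^1$-small maps. Combined with generating functions, it gives homological estimates when the graphs of an entire contact isotopy remain in the neighborhood, which requires $\log a_\phi$ to be small. In another direction, translated points exist when $\phi$ is generated by a contact Hamiltonian of small oscillation; see Shelukhin \cite{Shelukhin}, Oh \cite{Oh} and Cant \cite{CantBarcode}. There are also global results for the identity component under assumptions on $(Y,\alpha)$, for example in the fillable and hypertight settings \cite{AlbersMerry,AlbersFuchsMerry,MeiwesNaef}. Hypotheses on conformal factors are common in $C^0$ contact topology \cite{Usher}, and they cannot always be removed: Zhang has shown that a form of $C^0$-rigidity of the contact Poisson bracket fails without one \cite{Zhang}.

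Next we consider maps that are not smooth. Let $\overline{\mathcal U}$ be the set of maps $h\colon Y\to Y$ with $d(h,\id)<\epsilon$ that are uniform limits of contactomorphisms. It contains all {\bf contact homeomorphisms} that are $\epsilon$-close to the identity. Such a map has no conformal factor, but we can still consider the sets
$$T_t(h)\coloneqq\{x\in Y;\ h(x)=\phi_R^t(x)\}.$$

\begin{thm}
\label{thm:Homeo}
For every non-zero $\beta\in H^*(Y)$ there is a function $c(\beta;\cdot)\colon\overline{\mathcal U}\to\R$ such that the following hold.
\begin{enumerate}
\item We have $c(\beta;\id)=0$ and $|c(\beta;h)-c(\beta;h')|\le C\,d(h,h')$.
\item For $t=c(\beta;h)$, the set $T_t(h)$ is non-empty. If $h$ is a contactomorphism, then it has a translated point with time-shift $t$.
\item If $\beta\gamma\ne0$, then $c(\beta\gamma;h)\ge c(\beta;h)$. If both numbers are equal to $t$, then $\gamma$ restricts non-trivially to every open neighborhood of $T_t(h)$.
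\end{enumerate}
In particular, if $\mu$ generates $H^{2n+1}(Y)$, then $c(1;h)<c(\mu;h)$ unless $h=\phi_R^t$ for some $t$.
\end{thm}

Part (2) is not a topological statement. If $\xi$ has a nowhere vanishing section, as is the case on $S^3$, then its flow for a short positive time moves no point along a short Reeb trajectory. Continuity results of the type in Part (1) were known in special manifolds. Serraille and Stojisavljevi\'c treat Sandon's spectral norm on $\R^{2n}\times S^1$ \cite{SerrailleStojisavljevic}, and Asano, Ike, Kuo and Li show that a $C^0$-small contactomorphism of a cosphere bundle has a sheaf quantization that is small in the interleaving distance \cite{AIKL}. Hedicke and Shelukhin prove a $C^0$-continuity property of the contact Hofer norm \cite{HedickeShelukhin}. Part (3) is modeled on the Arnold-type principle of Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}.

Let $\langle\cdot,\cdot\rangle$ be the Hermitian product on $\C^{n+1}$, linear in the first variable. The standard contact form on the unit sphere is $\alpha_z(v)=\OP{Im}\langle v,z\rangle$.

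\begin{thm}
\label{thm:Sphere}
Let $\phi$ be a contactomorphism of the standard $S^{2n+1}$, $n\ge1$, such that $\langle\phi(x),x\rangle\ne0$ for all $x$. Then $\phi$ has at least two translated points. In particular, this holds if $\phi$ moves every point a spherical distance less than $\pi/2$.
\end{thm}

The hypothesis says that the images of $x$ and $\phi(x)$ in $\CP^n$ are always at distance strictly less than the diameter of $\CP^n$. Cant's examples \cite{CantSphere} show that the strict inequality cannot be relaxed.

Translated points are leafwise fixed points of the lift of $\phi$ to the symplectization \cite{AlbersMerry}. The theory of leafwise fixed points of small maps goes back to Moser \cite{Moser}, and Ziltener treats $C^0$-small Hamiltonian flows by passing to a local symplectic reduction of the product \cite{Ziltener}. We use a reduction of the same kind. The difficulty is that the lift of a $C^0$-small contactomorphism is not $C^0$-small, so that its graph leaves any given compact neighborhood of the diagonal. The following result overcomes this. We write $\alpha_x$ and $\alpha_y$ for the pull-backs of $\alpha$ under the two projections of $Y\times Y$.

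\begin{prop}[A Weinstein neighborhood for all conformal factors]
\label{prop:Chart}
There is a hypersurface $P\subset Y\times Y$, containing the diagonal and transverse to the vector field $(0,R)$, and an open embedding
$$\Psi\colon(0,\infty)_a\times P\hookrightarrow T^*Y$$
such that $\Psi^*(p\,dq)=a\alpha_x-\alpha_y$ and $\Psi(1,x,x)=(x,0)$.
\end{prop}

The point is that $P$ does not shrink as $a\to0$ or $a\to\infty$. For the standard $\R^{2n+1}$, an explicit embedding with this feature was used by Bhupal \cite{Bhupal} and Sandon \cite{Sandon11}. In general we obtain it by showing that the Liouville flow of $a\alpha_x-\alpha_y$ contracts all of $(0,\infty)\times P$ onto the diagonal. The graph of $\phi$ then becomes an embedded exact Lagrangian in $T^*Y$, to which the theory of nearby Lagrangians applies without any isotopy.

Section \ref{sec:Sheaves} collects what we need about exact Lagrangians in cotangent bundles. Proposition \ref{prop:Chart} is proved in Section \ref{sec:Chart}. Section \ref{sec:Graph} introduces the Lagrangian graph of a contactomorphism and its spectral numbers. Theorems \ref{thm:Main} and \ref{thm:Homeo} are deduced in Section \ref{sec:Proofs}, and the sphere is treated in Section \ref{sec:Sphere}. Appendix \ref{sec:Linearization} recalls the linearization of Liouville vector fields.

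\section{Sheaf-theoretic preliminaries}
\label{sec:Sheaves}

The material in this section is known, and the contact form plays no role in it. We include proofs of the estimates in the precise form that is used later. Our reference for microsupports is \cite{KS}.

\subsection{Quantization of exact Lagrangians}

Let $L\subset T^*Y$ be a closed connected embedded Lagrangian, and let $u\colon L\to\R$ satisfy $du=p\,dq|_L$. We call $(L,u)$ an {\bf exact pair}. It determines the conic Lagrangian
$$\Lambda(L,u)\coloneqq\{(q,u(q,p);\,-\tau p,\tau);\ (q,p)\in L,\ \tau>0\}\subset T^*(Y\times\R_t).$$

\begin{thm}[Guillermou {\cite[Parts 12 and 13]{Guillermou}}]
\label{thm:Guillermou}
For every exact pair $(L,u)$ there is a bounded complex of sheaves $F=F(L,u)$ on $Y\times\R$, unique up to isomorphism, such that:
\begin{itemize}
\item outside of the zero section, the microsupport $SS(F)$ equals $\Lambda(L,u)$, and $F$ is simple along it;
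\item $F$ vanishes for $t\ll0$, and is the constant sheaf $\kk$ for $t\gg0$.
\end{itemize}
\end{thm}

It is essential for us that $L$ is not assumed to be Hamiltonian isotopic to the zero section $0_Y$. The Floer-theoretic counterpart of this result is due to Fukaya--Seidel--Smith \cite{FSS}, Nadler \cite{Nadler}, Abouzaid \cite{Abouzaid} and Kragh \cite{Kragh}.

We use the non-characteristic deformation lemma \cite[Proposition 2.7.2]{KS} in the following form. Let $\Omega_r\subset Y\times\R$ be an increasing family of open sets, indexed by an open interval, with $\Omega_r=\bigcup_{s<r}\Omega_s$ and with $\Omega_r\setminus\Omega_s$ relatively compact. Put $Z_s=\bigcap_{r>s}\overline{\Omega_r\setminus\Omega_s}$. Suppose that, for all $s\le r$, each point of $Z_s\setminus\Omega_r$ is a smooth boundary point of $\Omega_r$ at which the outward conormal is not in $SS(F)$. Then the restriction $H^*(\bigcup_r\Omega_r;F)\to H^*(\Omega_s;F)$ is an isomorphism for every $s$.

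Since $-dt$ is nowhere in $SS(F)$, restriction to $\{t\gg0\}$ gives an isomorphism of $H^*(Y)$-modules
\begin{equation}
\label{eq:global}
H^*(Y\times\R;F)\cong H^*(Y).
\end{equation}
It is canonical up to a non-zero scalar.

\begin{lem}
\label{lem:Morse}
If $L$ is transverse to $0_Y$, then $\#(L\cap0_Y)\ge\sum_i\dim H^i(Y)$.
\end{lem}

\begin{proof}
The graph of $dt$ meets $SS(F)$ transversely, in one point for each point of $L\cap0_Y$. Since $F$ is simple, the local cohomology $(R\Gamma_{\{t\ge t_0\}}F)_{(q_0,t_0)}$ at each such point has total dimension one \cite[Section 7.5]{KS}. The sublevel sets of $t$ meet the support of $F$ in compact sets. The claim follows from \eqref{eq:global} and the Morse inequalities for sheaves \cite[Proposition 5.4.20]{KS}. See also \cite{Ike}.
\end{proof}

\subsection{Spectral numbers}

Regard a non-zero class $\beta\in H^*(Y)$ as an element of $H^*(Y\times\R;F)$ by \eqref{eq:global}. Following Viterbo \cite{Viterbo}, define its {\bf spectral number} by
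$$c(\beta;L,u)\coloneqq\inf\{s\in\R;\ \beta|_{Y\times(-\infty,s)}\ne0\}.$$
It is finite, because $F$ vanishes for $t\ll0$ and is constant for $t\gg0$. Directly from the definition,
\begin{equation}
\label{eq:basic}
c(\beta;L,u+s)=c(\beta;L,u)+s\quad\text{and}\quad c(\beta\gamma;L,u)\ge c(\beta;L,u)
\end{equation}
for $s\in\R$ and $\beta\gamma\ne0$. The next lemma is a quantitative form of the Lusternik--Schnirelmann argument for sheaves; compare \cite{AsanoIke}.

\begin{lem}
\label{lem:LS}
Let $\beta\gamma\ne0$, let $U\subset Y$ be an open set, possibly empty, with $\gamma|_U=0$, and let $\chi\colon Y\to[0,1]$ be a smooth function equal to $1$ on $Y\setminus U$. Let $s\in\R$ and $\delta>0$. Assume that no point $(q,p)\in L$ satisfies all of
\begin{equation}
\label{eq:forbidden}
q\in\OP{supp}\chi,\qquad |p|\le2\delta\max|d\chi|,\qquad |u(q,p)-s|\le\delta.
\end{equation}
If $c(\beta;L,u)>s-\delta$, then $c(\beta\gamma;L,u)\ge s+\delta$.
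\end{lem}

\begin{proof}
Consider the open sets
$$\Omega_r\coloneqq\{(q,t);\ t<s-\delta+2\delta r\chi(q)\},\qquad 0<r<1,$$
and their union $\Omega_1$. For $r'\le r$, a point $(q,t)$ of $Z_{r'}\setminus\Omega_r$ lies on $\partial\Omega_r$ and has $q\in\OP{supp}\chi$. The outward conormal there is $dt-2\delta r\,d\chi$. If it belonged to $SS(F)$, then $(q,2\delta r\,d\chi_q)$ would be a point of $L$ satisfying \eqref{eq:forbidden}. Hence $H^*(\Omega_1;F)\to H^*(\Omega_r;F)$ is an isomorphism for all $r$.

Since $c(\beta;L,u)>s-\delta$, the class $\beta$ vanishes on $\Omega_r$ for small $r$, and therefore on $\Omega_1$. The class $\gamma$ vanishes on $U\times\R$. By the relative cup product, $\beta\gamma$ vanishes on $\Omega_1\cup(U\times\R)$, and this set contains $Y\times(-\infty,s+\delta)$.
\end{proof}

\subsection{Comparison of two exact pairs}

The following lemma is only needed for Theorem \ref{thm:Homeo}. It is part of the relation between spectral numbers and morphisms of sheaves described in \cite{GuillermouViterbo}.

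\begin{lem}
\label{lem:Comparison}
Let $(L_0,u_0)$ and $(L_1,u_1)$ be exact pairs such that $|u_1-u_0|\le\delta$ on $L_0\cap L_1$. Then $|c(\beta;L_1,u_1)-c(\beta;L_0,u_0)|\le\delta$ for every $\beta\ne0$.
\end{lem}

\begin{proof}
By \eqref{eq:basic} and symmetry, it is enough to show that $c(\beta;L_0,u_0)\le c(\beta;L_1,u_1)$ whenever $u_0<u_1$ on $L_0\cap L_1$. Write $F_0=F(L_0,u_0)$ and $F_1^s=F(L_1,u_1+s)$.

Choose $t_0$ so that $F_0$ is constant on $Y\times[t_0,\infty)$, and then $S>0$ so that $F_1^S$ is supported in this set. Then
$$\OP{Hom}(F_0,F_1^S)\cong H^0(Y\times\R;F_1^S)\cong\kk,$$
and a non-zero element is a morphism $F_0\to F_1^S$ which is an isomorphism for $t\gg0$.

For $0\le s\le S$, the Legendrian lifts of $(L_0,u_0)$ and $(L_1,u_1+s)$ to $J^1Y$ are disjoint. Hence there is a compactly supported contact isotopy of $J^1Y$ that fixes the former and takes the lift of $(L_1,u_1+S)$ to the lift of $(L_1,u_1)$. By \cite[Proposition 3.2 and Theorem 3.7]{GKS}, it induces an auto-equivalence $\Phi$ of the derived category of sheaves on $Y\times\R$. This functor moves microsupports by the time-one map of the isotopy, preserves simplicity, and is the identity outside of a compact subset of $Y\times\R$. The uniqueness in Theorem \ref{thm:Guillermou} gives $\Phi(F_0)\cong F_0$ and $\Phi(F_1^S)\cong F_1^0$.

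We obtain a morphism $F_0\to F_1^0$ which is an isomorphism for $t\gg0$. Under \eqref{eq:global} it acts on $H^*(Y)$ by a non-zero scalar. So if $\beta$ vanishes on $Y\times(-\infty,s)$ as a class for $F_0$, then it does so as a class for $F_1^0$.
\end{proof}

\section{Proof of Proposition \ref{prop:Chart}}
\label{sec:Chart}

\subsection{Slices and their Liouville vector fields}
\label{sec:Slices}

A {\bf slice} is an embedded hypersurface $P\subset Y\times Y$, not necessarily closed, that contains the diagonal and is transverse to $(0,R)$. We write points of $P$ as $(x,y)$ and tangent vectors as $(v,v')$. Set
$$\theta\coloneqq(\alpha_x-\alpha_y)|_P.$$
By transversality, the projection $T_{(x,y)}P\to T_xY\oplus(T_yY/\R R)$ is an isomorphism. Hence there is a unique function $\kappa\colon P\to\R$ such that $\widehat R\coloneqq(R,\kappa R)$ is tangent to $P$, and there is a splitting
$$TP=\R\widehat R\oplus E_1\oplus E_2,$$
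where
$$E_1=\{(v,v')\in TP;\ v\in\xi,\ v'\in\R R\},\qquad E_2=\{(v,v')\in TP;\ v=0\}.$$
The form $d\alpha_x$ is non-degenerate on $E_1$ and has kernel $\R\widehat R\oplus E_2$. The form $d\alpha_y$ is non-degenerate on $E_2$ and has kernel $\R\widehat R\oplus E_1$. Define sections $A$ of $E_1$ and $B$ of $E_2$ by
\begin{equation}
\label{eq:AB}
d\alpha_x(A,\cdot)=\theta\ \text{ on }E_1,\qquad -d\alpha_y(B,\cdot)=\theta\ \text{ on }E_2.
\end{equation}
Then $\theta(A)=\theta(B)=0$. Since $\theta=-\alpha_y$ on $E_1\oplus E_2$, it follows that
$$A=(A_1,0)\quad\text{and}\quad B=(0,B_2),\qquad\text{with }A_1\in\xi_x,\ B_2\in\xi_y.$$

Now consider
$$W\coloneqq(0,\infty)_a\times P,\qquad\lambda\coloneqq a\alpha_x-\alpha_y,\qquad N\coloneqq\{(1,x,x);\ x\in Y\}\subset W.$$

\begin{lem}
\label{lem:Liouville}
The form $d\lambda$ is symplectic, and the Liouville vector field, defined by $\iota_Zd\lambda=\lambda$, is
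\begin{equation}
\label{eq:Z}
Z=(a-\kappa)\,\partial_a+\frac1a\,A+B.
\end{equation}
\end{lem}

\begin{proof}
We have $d\lambda=da\wedge\alpha_x+a\,d\alpha_x-d\alpha_y$. The three terms are symplectic forms on the three summands of $TW=(\R\partial_a\oplus\R\widehat R)\oplus E_1\oplus E_2$, and each has the other two summands as its kernel. So $d\lambda$ is symplectic.

Let $Z$ be given by \eqref{eq:Z}. Then $\iota_Zd\lambda$ vanishes on $\partial_a$, takes the value $a-\kappa$ on $\widehat R$, and equals $\theta$ on $E_1\oplus E_2$ by \eqref{eq:AB}. The same is true of $\lambda$, since $\alpha_x$ vanishes on $E_1\oplus E_2$.
\end{proof}

Note that $\kappa$, $A$ and $B$ do not depend on $a$. Thus a function on $P$ that increases along both $A$ and $B$ increases along $Z$ for all values of $a$ at once. This is the source of the uniformity in Proposition \ref{prop:Chart}.

\begin{defn}
\label{defn:Contracting}
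A slice $P$ is {\bf contracting} if the following hold.
\begin{enumerate}[label={(S\arabic*)},ref=(S\arabic*)]
\item\label{S1} The form $\theta$ vanishes on $T_{(x,x)}P$ for all $x\in Y$.
\item\label{S2} The function $\kappa$ is positive.
\item\label{S3} There is a smooth function $\rho\colon P\to[0,\infty)$, vanishing precisely on the diagonal, such that $\{\rho\le\rho(z)\}$ is compact for each $z\in P$, and such that $d\rho(A)>0$ and $d\rho(B)>0$ away from the diagonal.
\end{enumerate}
\end{defn}

Since $\theta(\widehat R)=1-\kappa$, Condition \ref{S1} says that $\kappa=1$ and $A=B=0$ along the diagonal.

\begin{prop}
\label{prop:Embedding}
For every contracting slice there is an open embedding $\Psi\colon W\to T^*Y$ with $\Psi^*(p\,dq)=\lambda$ and $\Psi(1,x,x)=(x,0)$.
\end{prop}

\begin{proof}
We have $\lambda=(a-1)\alpha_x+\theta$. By \ref{S1}, $\lambda$ vanishes at every point of $N$, and $N\cong Y$ is a closed Lagrangian submanifold. In view of Lemma \ref{lem:Linearization}, it remains to show that each trajectory $(a(t),z(t))$ of $-Z$ exists for all $t\ge0$ and approaches $N$.

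Along such a trajectory,
\begin{equation}
\label{eq:ODE}
\frac{d}{dt}\rho=-\frac1a\,d\rho(A)-d\rho(B)\le-d\rho(B)\le0,\qquad\frac{d}{dt}a=\kappa-a.
\end{equation}
So $z(t)$ remains in the compact set $P_0=\{\rho\le\rho(z(0))\}$. By \ref{S2}, there is a compact interval in $(0,\infty)$ that contains $a(0)$ and $\kappa(P_0)$, and $a(t)$ cannot leave it. The trajectory thus stays in a compact subset of $W$, and exists for all $t\ge0$.

For each $\eta>0$, the function $d\rho(B)$ has a positive lower bound on $P_0\cap\{\rho\ge\eta\}$. Hence $\rho(z(t))\to0$, and so $\kappa(z(t))\to1$. The second equation in \eqref{eq:ODE} then gives $a(t)\to1$.
\end{proof}

\subsection{Existence of a contracting slice}

Proposition \ref{prop:Chart} follows from Proposition \ref{prop:Embedding} together with the next lemma.

\begin{lem}
\label{lem:Existence}
Every $(Y,\alpha)$ has a contracting slice.
\end{lem}

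\begin{proof}
For $d(x,y)$ less than the injectivity radius, let $g\colon[0,1]\to Y$ be the shortest geodesic from $x$ to $y$, and put
$$\ell(x,y)\coloneqq\int_g\alpha,\qquad w\coloneqq\dot g(0)\in T_xY.$$
The function $\ell$ is smooth. If $J$ is the Jacobi field along $g$ with $J(0)=v$ and $J(1)=v'$, then Cartan's formula gives
\begin{equation}
\label{eq:variation}
d\ell(v,v')=\alpha(v')-\alpha(v)+\int_0^1d\alpha(J,\dot g)\,dt.
\end{equation}
On the diagonal we have $\ell=0$ and $d\ell(0,R)=1$. Hence, for $r>0$ sufficiently small,
$$P\coloneqq\{(x,y);\ d(x,y)<r,\ \ell(x,y)=0\}$$
is a slice, and it is uniformly transverse to $(0,R)$. By \eqref{eq:variation},
\begin{equation}
\label{eq:theta}
\theta(v,v')=\int_0^1d\alpha(J,\dot g)\,dt\qquad\text{for }(v,v')\in TP.
\end{equation}
This proves \ref{S1}. In particular $\kappa=1$ on the diagonal, so \ref{S2} holds for small $r$.

To verify \ref{S3}, identify the tangent spaces along $g$ by parallel transport. All error terms below are uniform, since $Y$ is compact. We have
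$$J(t)=(1-t)v+tv'+O(|w|^2)(|v|+|v'|),$$
so \eqref{eq:theta} becomes
$$\theta(v,v')=\tfrac12\,d\alpha(v+v',w)+O(|w|^2)(|v|+|v'|).$$
Here $d\alpha$ may be evaluated at either $x$ or $y$, since the difference is absorbed in the error term. The Reeb component of $v'$ is bounded by a constant times $|v|$ on $E_1$, and by a constant times the $\xi$-component of $v'$ on $E_2$. Consequently \eqref{eq:AB} reads
\begin{align*}
d\alpha(A_1,v)&=\tfrac12\,d\alpha(v,w)+O(|w|^2)|v|&&\text{for }v\in\xi_x,\\
-d\alpha(B_2,v')&=\tfrac12\,d\alpha(v',w)+O(|w|^2)|v'|&&\text{for }v'\in\xi_y.
\end{align*}
The equation $\ell=0$ implies that $\alpha(w)=O(|w|^2)$, at both $x$ and $y$. Since $d\alpha|_\xi$ is non-degenerate, we conclude that
$$A_1=-\tfrac12w+O(|w|^2),\qquad B_2=\tfrac12w+O(|w|^2).$$

Let $\rho=d(x,y)^2=|w|^2$. By the first variation formula, $d\rho(v,v')$ is twice the Riemannian product of $w$ and $v'-v$. Hence
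$$d\rho(A)=|w|^2+O(|w|^3),\qquad d\rho(B)=|w|^2+O(|w|^3).$$
For $r$ sufficiently small, both are positive away from the diagonal. Finally, $\{\rho\le r'^2\}\subset P$ is compact for each $r'<r$.
\end{proof}

\section{The Lagrangian graph of a contactomorphism}
\label{sec:Graph}

In this section $P$ is any contracting slice, and $\Psi$ is the embedding from Proposition \ref{prop:Embedding}.

\subsection{Time functions and graphs}

\begin{defn}
A {\bf time function} for a contactomorphism $\phi$ is a continuous function $u\colon Y\to\R$ such that, with
$$y(x)\coloneqq\phi_R^{-u(x)}(\phi(x)),$$
we have $(x,y(x))\in P$ for all $x\in Y$.
\end{defn}

Since $P$ is transverse to $(0,R)$, a time function is smooth by the implicit function theorem. Given $\phi$ and $u$, define
$$\Gamma\colon Y\to W,\quad\Gamma(x)=(a_\phi(x),x,y(x)),\qquad L_\phi\coloneqq\Psi(\Gamma(Y))\subset T^*Y.$$
The map $\Gamma$ is an embedding, because it is a section of the projection $(a,x,y)\mapsto x$. We use $\Psi\circ\Gamma$ to regard $u$ as a function on $L_\phi$.

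\begin{lem}
\label{lem:Graph}
\begin{enumerate}
\item $(L_\phi,u)$ is an exact pair.
\item The point $\Psi(\Gamma(x))$ lies on $0_Y$ if and only if $x$ is a translated point of $\phi$ with time-shift $u(x)$. In this case it is equal to $(x,0)$.
\item Such an intersection point is transverse if and only if the translated point is non-degenerate.
\end{enumerate}
\end{lem}

\begin{proof}
(1): The Reeb flow preserves $\alpha$, and $\phi(x)=\phi_R^{u(x)}(y(x))$. Hence $a_\phi\alpha=\phi^*\alpha=y^*\alpha+du$, which is to say that
\begin{equation}
\label{eq:exact}
\Gamma^*\lambda=du.
\end{equation}

(2): Since $\Psi$ is injective and $\Psi(N)=0_Y$, the condition is that $\Gamma(x)\in N$. This means that $a_\phi(x)=1$ and $y(x)=x$.

(3): The vectors tangent to both $\Gamma(Y)$ and $N$ at $\Gamma(x)$ correspond to the $v\in T_xY$ with $da_\phi(v)=0$ and $dy(v)=v$. The form $\lambda$ vanishes at the points of $N$, so $du_x=0$ by \eqref{eq:exact}. Therefore $dy_x$ is the differential at $x$ of $\phi_R^{-t}\circ\phi$, where $t=u(x)$.
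\end{proof}

\subsection{Spectral numbers along a sequence}

The next lemma is applied both to a single contactomorphism and to a uniformly convergent sequence.

\begin{lem}
\label{lem:Sequence}
Let $\phi_j$ be contactomorphisms with time functions $u_j$ and graphs $\Gamma_j$, and suppose that $c(\beta;L_{\phi_j},u_j)\to s$. Let $K\subset Y$ be a closed set containing every point $q$ for which
\begin{equation}
\label{eq:limit}
\Gamma_j(x_j)\to(1,q,q)\quad\text{and}\quad u_j(x_j)\to s
\end{equation}
along some subsequence and for some points $x_j\in Y$. Then $K\neq\emptyset$. Moreover, if $\beta\gamma\ne0$ and $\gamma$ vanishes on an open neighborhood of $K$, then
$$\liminf_{j\to\infty}c(\beta\gamma;L_{\phi_j},u_j)>s.$$
\end{lem}

\begin{proof}
We first prove the second claim, allowing $K$ to be empty. Let $U\supset K$ be open with $\gamma|_U=0$. Choose a smooth function $\chi\colon Y\to[0,1]$ which equals $1$ on $Y\setminus U$ and whose support is disjoint from $K$.

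We claim that there is a $\delta>0$ such that, for all large $j$, no point of $L_{\phi_j}$ satisfies \eqref{eq:forbidden}. Otherwise we find a subsequence, and points $\Psi(\Gamma_j(x_j))=(q_j,p_j)$, with
$$q_j\to q\in\OP{supp}\chi,\qquad p_j\to0,\qquad u_j(x_j)\to s.$$
Since $\Psi$ is an open embedding and $(q,0)=\Psi(1,q,q)$, we get $\Gamma_j(x_j)\to(1,q,q)$. Then $q\in K$, which contradicts the choice of $\chi$.

For large $j$ we also have $c(\beta;L_{\phi_j},u_j)>s-\delta$. Lemma \ref{lem:LS} then gives $c(\beta\gamma;L_{\phi_j},u_j)\ge s+\delta$.

If $K$ were empty, we could apply this with $U=\emptyset$ and $\gamma=1$, which would contradict $c(\beta;L_{\phi_j},u_j)\to s$.
\end{proof}

\begin{prop}
\label{prop:Count}
Let $\phi$ be a contactomorphism with a time function $u$, and let $T$ be the set of those $x\in Y$ that are translated points with time-shift $u(x)$.
\begin{enumerate}
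\item Every spectral number $c(\beta;L_\phi,u)$ belongs to $u(T)$.
\item The set $T$ has at least $\OP{cl}(Y)+1$ elements.
\item If all points of $T$ are non-degenerate, then $T$ has at least $\sum_i\dim H^i(Y)$ elements.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:Sequence} to the constant sequence $\phi_j=\phi$, with $s=c(\beta;L_\phi,u)$. By continuity and Lemma \ref{lem:Graph}(2), we may take $K=T\cap u^{-1}(s)$. This gives (1).

For (2) we may assume that $T$ is finite. Then every class of positive degree vanishes on a neighborhood of $T$. Let $\gamma_1\cdots\gamma_m\ne0$ be a product of $m=\OP{cl}(Y)$ such classes. Lemma \ref{lem:Sequence} gives
$$c(1;L_\phi,u)<c(\gamma_1;L_\phi,u)<\cdots<c(\gamma_1\cdots\gamma_m;L_\phi,u).$$
By (1), the function $u$ takes at least $m+1$ values on $T$.

Part (3) follows from Lemmas \ref{lem:Morse} and \ref{lem:Graph}.
\end{proof}

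\section{Proofs of Theorem \ref{thm:Main} and Theorem \ref{thm:Homeo}}
\label{sec:Proofs}

Fix the contracting slice $P$ from Lemma \ref{lem:Existence}. The map
$$P\times\R\to Y\times Y,\qquad(x,y,t)\mapsto(x,\phi_R^t(y)),$$
restricts to a diffeomorphism from a neighborhood of $\{(x,x,0)\}$ onto a neighborhood of the diagonal. Choose $\epsilon>0$, less than the convexity radius, so that the latter neighborhood contains $\{d(x,y)\le\epsilon\}$. Let $\mathfrak t(x,y)$ be the last component of the inverse map. It is a smooth function that vanishes on the diagonal and satisfies
$$\big(x,\phi_R^{-\mathfrak t(x,y)}(y)\big)\in P.$$
Choose $C>0$ such that
\begin{equation}
\label{eq:Lipschitz}
|\mathfrak t(x,y)-\mathfrak t(x,y')|\le C\,d(y,y')\qquad\text{whenever }d(x,y),\,d(x,y')\le\epsilon.
\end{equation}

\subsection{Proof of Main Theorem \ref{thm:Main}}

Suppose that $\phi$ and $\sigma$ satisfy \eqref{eq:transverse}. Then
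$$u(x)\coloneqq\sigma(x)+\mathfrak t\big(x,\phi_R^{-\sigma(x)}(\phi(x))\big)$$
is a time function for $\phi$, and the two estimates are Parts (2) and (3) of Proposition \ref{prop:Count}.

If $d(\phi,\id)<\epsilon$, we take $\sigma=0$ and obtain the time function
\begin{equation}
\label{eq:uphi}
u_\phi(x)\coloneqq\mathfrak t(x,\phi(x)).
\end{equation}
By \eqref{eq:Lipschitz} it satisfies $|u_\phi|\le C\,d(\phi,\id)$. This bounds the time-shifts of the translated points counted by Proposition \ref{prop:Count}. \qed

\subsection{Proof of Theorem \ref{thm:Homeo}}

For a contactomorphism with $d(\phi,\id)<\epsilon$, set
$$c(\beta;\phi)\coloneqq c(\beta;L_\phi,u_\phi).$$
Let $\psi$ be a second such contactomorphism. A point of $W$ determines its coordinate $x$, so a point of $L_\phi\cap L_\psi$ comes from the same $x\in Y$ for both maps. The two primitives at this point differ by $u_\phi(x)-u_\psi(x)$. By \eqref{eq:Lipschitz}, this is at most $C\,d(\phi,\psi)$ in absolute value. Lemma \ref{lem:Comparison} now gives
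$$|c(\beta;\phi)-c(\beta;\psi)|\le C\,d(\phi,\psi).$$
Hence $c(\beta;\cdot)$ has a unique continuous extension to $\overline{\mathcal U}$, with the same Lipschitz constant. Since $u_{\id}=0$, Proposition \ref{prop:Count}(1) shows that $c(\beta;\id)=0$. This proves (1). The same proposition gives the statement about contactomorphisms in (2).

Let $h\in\overline{\mathcal U}$, and let $\phi_j$ be contactomorphisms with $d(\phi_j,\id)<\epsilon$ that converge uniformly to $h$. Put $s=c(\beta;h)$ and $u_j=u_{\phi_j}$. If $q$ satisfies \eqref{eq:limit}, then $x_j\to q$ and $y_j(x_j)\to q$, so that
$$h(q)=\lim\phi_j(x_j)=\lim\phi_R^{u_j(x_j)}(y_j(x_j))=\phi_R^s(q).$$
Thus Lemma \ref{lem:Sequence} applies with $K=T_s(h)$. It shows that $T_s(h)\ne\emptyset$, which completes (2). It also shows that $c(\beta\gamma;h)>s$ whenever $\gamma$ vanishes on a neighborhood of $T_s(h)$. Together with \eqref{eq:basic}, this proves (3).

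Finally, suppose that $c(1;h)=c(\mu;h)=t$. The class $\mu$ vanishes on every proper open subset of the connected manifold $Y$. By (3), the only open neighborhood of $T_t(h)$ is $Y$ itself. Hence $T_t(h)=Y$, that is, $h=\phi_R^t$. \qed

\section{Computations for the standard sphere (Proof of Theorem \ref{thm:Sphere})}
\label{sec:Sphere}

Let $Y=S^{2n+1}\subset\C^{n+1}$ with $\alpha_z(v)=\OP{Im}\langle v,z\rangle$. Then
$$R_z=iz,\qquad\xi_z=\{v;\ \langle v,z\rangle=0\},\qquad d\alpha(v,v')=2\OP{Im}\langle v',v\rangle.$$
Consider
$$P\coloneqq\{(x,y);\ \langle y,x\rangle\text{ is real and positive}\},\qquad b\coloneqq\langle y,x\rangle\colon P\to(0,1].$$

\begin{lem}
\label{lem:SphereSlice}
The set $P$ is a contracting slice.
\end{lem}

\begin{proof}
Inside the open set $\{\OP{Re}\langle y,x\rangle>0\}$, the set $P$ is the zero locus of $\OP{Im}\langle y,x\rangle$. The derivative of this function along $(0,iy)$ equals $b>0$ on $P$. So $P$ is a slice, with tangent spaces given by
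$$\OP{Im}\big(\langle v',x\rangle+\langle y,v\rangle\big)=0.$$
The vector $(ix,iy)$ satisfies this equation. Hence $\kappa=1$, which gives \ref{S2}.

A vector in $E_1$ has the form $(v,siy)$ with $v\in\xi_x$ and $sb=-\OP{Im}\langle y,v\rangle$. The value of $\theta$ on it is
$$-s=-\tfrac1b\OP{Im}\langle v,y\rangle.$$
A vector in $E_2$ has the form $(0,v'+siy)$ with $v'\in\xi_y$ and $sb=-\OP{Im}\langle v',x\rangle$. The value of $\theta$ on it is
$$-s=\tfrac1b\OP{Im}\langle v',x\rangle.$$
Solving \eqref{eq:AB}, we find
$$A_1=-\frac{y-bx}{2b}\in\xi_x,\qquad B_2=-\frac{x-by}{2b}\in\xi_y.$$
Both vanish on the diagonal. Together with $\kappa=1$, this gives \ref{S1}.

Let $\rho=1-b$. It vanishes precisely on the diagonal, and $\{b\ge b_0\}\subset P$ is compact for every $b_0>0$. Moreover,
$$d\rho(A)=-\langle y,A_1\rangle=\frac{1-b^2}{2b},\qquad d\rho(B)=-\langle B_2,x\rangle=\frac{1-b^2}{2b}.$$
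These are positive away from the diagonal, which proves \ref{S3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sphere}]
The function $x\mapsto\langle\phi(x),x\rangle$ has no zeros, and $S^{2n+1}$ is simply connected. So there is a continuous function $u$ such that $e^{-iu(x)}\langle\phi(x),x\rangle>0$ for all $x$. Since $\phi_R^t(z)=e^{it}z$, this is a time function for $\phi$ with respect to the slice in Lemma \ref{lem:SphereSlice}. As $\OP{cl}(S^{2n+1})=1$, Proposition \ref{prop:Count}(2) gives two translated points.

If $\phi$ moves every point a distance less than $\pi/2$, then $\OP{Re}\langle\phi(x),x\rangle>0$, and the hypothesis holds.
\end{proof}

\appendix

\section{Linearization of Liouville vector fields}
\label{sec:Linearization}

The following lemma is a consequence of the linearization theorem for Euler-like vector fields. We follow the argument of Bursztyn--Lima--Meinrenken \cite{BLM} and Meinrenken \cite{Meinrenken}.

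\begin{lem}
\label{lem:Linearization}
Let $(W,d\lambda)$ be an exact symplectic manifold with Liouville vector field $Z$, and let $N\subset W$ be a closed Lagrangian submanifold such that $\lambda_z=0$ for all $z\in N$. Assume that the flow $\phi_Z^{-t}$ is defined on all of $W$ for $t\ge0$, and that each of its trajectories enters every neighborhood of $N$. Then there is an open embedding $\Psi\colon W\to T^*N$ with $\Psi^*(p\,dq)=\lambda$ and $\Psi(z)=(z,0)$ for $z\in N$.
\end{lem}

\begin{proof}
\emph{Step 1: the linear part of $Z$.} The field $Z$ vanishes on $N$. Its linearization $D$ at $z\in N$ satisfies
$$d\lambda(Dv,v')+d\lambda(v,Dv')=d\lambda(v,v'),$$
and $Dv'=0$ for $v'\in T_zN$. Since $N$ is Lagrangian, $Dv-v\in T_zN$ for every $v\in T_zW$. Thus $D$ induces the identity on the normal bundle $\nu$ of $N$.

Identify a neighborhood of $N$ with a disk bundle in $\nu$. Let $E$ be the Euler vector field and let $m_s$ be fiberwise multiplication by $s$. In local coordinates $(x,v)$ on $\nu$,
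$$Z-E=f(x,v)\,\partial_x+g(x,v)\,\partial_v,\qquad f=O(|v|),\quad g=O(|v|^2).$$

\emph{Step 2: linearization.} The vector fields
$$V_s\coloneqq s^{-1}m_s^*(Z-E)=s^{-1}f(x,sv)\,\partial_x+s^{-2}g(x,sv)\,\partial_v$$
extend smoothly to $s\in[0,1]$, and they vanish on $N$. Put $Z_s=m_s^*Z=E+sV_s$, so that $Z_0=E$ and $Z_1=Z$. Then
$$\partial_sZ_s=s^{-1}[E,Z_s]=[E,V_s]=[Z_s,V_s].$$
The flow $\psi_s$ of $V_s$ is defined near $N$ for $s\in[0,1]$, and it fixes $N$ pointwise. It satisfies
$$\partial_s(\psi_s^*Z_s)=\psi_s^*\big(\partial_sZ_s+[V_s,Z_s]\big)=0.$$
Hence $\psi_1^*Z=E$.

\emph{Step 3: the local model.} The form $\lambda'=\psi_1^*\lambda$ satisfies $\mathcal L_E\lambda'=\lambda'$, so it is homogeneous of degree one. Locally it therefore has the form
$$\lambda'=\sum M_{ij}(x)v_j\,dx_i+\sum e_j(x)\,dv_j.$$
The identity $\iota_E\lambda'=0$ gives $e_j=0$. Thus $\lambda'$ is the pull-back of $p\,dq$ under a bundle map $\nu\to T^*N$, which is an isomorphism because $d\lambda'$ is non-degenerate. We obtain a diffeomorphism $\Psi_0$ from a neighborhood $U$ of $N$ onto an open disk bundle in $T^*N$, with $\Psi_0^*(p\,dq)=\lambda$ and $\Psi_0(z)=(z,0)$ on $N$. In particular $\phi_Z^{-t}(U)\subset U$ and $\Psi_0\circ\phi_Z^{-t}=e^{-t}\Psi_0$ for $t\ge0$.

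\emph{Step 4: extension.} The open sets $U_t=(\phi_Z^{-t})^{-1}(U)$ increase with $t$, and by assumption they exhaust $W$. On $U_t$ define
$$\Psi\coloneqq e^t\cdot\Psi_0\circ\phi_Z^{-t}.$$
These definitions agree for different $t$. Each of them is an injective local diffeomorphism that pulls back $p\,dq$ to $e^t(\phi_Z^{-t})^*\lambda=\lambda$. Hence $\Psi$ is the sought embedding.
\end{proof}

\end{document}
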